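\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\cx}{{\mathbb C}}
\newcommand{\oP}{{\mathbb P}}
\newcommand{\oQ}{{\mathbb Q}}
\newcommand{\oR}{{\mathbb R}}
\newcommand{\oZ}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\rk}{\operatorname{rk}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Complex structures on six-manifolds]{Complex structures on six-manifolds from curves in twistor spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

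\begin{abstract}
We show that every closed, simply connected, almost complex $6$-manifold which is not spin admits a complex structure after connected sum with sufficiently many copies of $S^3\times S^3$.
\end{abstract}

\maketitle

A closed oriented $6$-manifold $M$ has an almost complex structure precisely when $w_2(M)$ has an integral lift. If $M$ is simply connected, the first Chern class identifies the homotopy classes of such structures with the lifts \cite{Wall}. Yau \cite[Problem 52]{Yau} asked whether every compact almost complex manifold of real dimension at least six admits a complex structure. Okonek and Van de Ven \cite{OV} took up the simply connected $6$-dimensional case, and asked in particular which cubic forms occur as the cup form on $H^2$ of a complex threefold.

The constructions known to us produce special families. The connected sums of copies of $S^3\times S^3$ are complex by the work of Calabi and Eckmann \cite{CE}, Clemens \cite{Cl}, Friedman \cite{Fr}, and Lu and Tian \cite{LT}. Further non-K\"ahler families are due to Kato \cite{Kato}, LeBrun \cite{LB}, and Hashimoto and Sano \cite{HS}. The most general existence theorem is that of Taubes \cite{Taubes}, which provides a twistor space for every closed oriented $4$-manifold after enough blow-ups. The cubic form of a twistor space, however, always has a linear factor. We know of no earlier result which realises arbitrary cubic forms, even over $\oQ$.

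Here we solve Yau's problem for simply connected non-spin $6$-manifolds, up to connected sum with copies of $S^3\times S^3$. One case of the construction, that of Todd genus at least two, draws on the study, by Bielawski and Zhang \cite{BZ}, of rational curves of higher degree in a twistor space $Z$ which are \emph{cohomologically stable}, i.e.\ for which $N_{C/Z}\otimes K_Z^{1/2}$ has no cohomology. In \cite{BZ} this condition produces a metric on the space of curves. It also implies that blowing up points of $C$ turns $C$ into a curve with normal bundle $\sO(-1)\oplus\sO(-1)$, along which surgery can be done holomorphically. As in \cite{BZ}, we control normal bundles through elementary modifications, and we import curves from the twistor space of the flat $\oR^4$. Writing $M_k=M\,\#\,k(S^3\times S^3)$, we prove:

\begin{mtheorem}
Let $M$ be a closed, simply connected, oriented smooth $6$-manifold which is almost complex and not spin. Then:
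\begin{itemize}
\item[(i)] $M_k$ admits a complex structure for all sufficiently large $k$;
\item[(ii)] if $c\in H^2(M,\oZ)$ is any primitive lift of $w_2(M)$, then, for all $k\geq k_0(M,c)$, $M_k$ admits a complex structure which induces the given orientation and has $c_1=c$.
\end{itemize}
\end{mtheorem}

Part (i) follows from (ii): since $w_2(M)\neq 0$, any lift is an odd multiple of a primitive one. Torsion in the homology of $M$ is allowed. As a consequence, every cubic form over $\oQ$ is the cup form of a simply connected compact complex threefold (Corollary \ref{cubic}). The theorem says nothing about spin manifolds, nor about $k=0$ in general.

Section \ref{smoothing} collects the operations on threefolds which we need; they go back to Clemens, Friedman, and Donaldson and Friedman. In \S\ref{curves} we construct threefolds with any Todd genus and a large supply of rigid rational curves. In \S\ref{six} we show that these threefolds realise all the required characteristic numbers, and prove Theorem A. The last section discusses the case $b_2=1$ and cubic forms.

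\section{Smoothing and surgery\label{smoothing}}

Homology has integer coefficients unless stated otherwise. For a compact complex threefold $Y$ we write $\chi(Y)=\chi(Y,\sO_Y)$, and we call $Y$ \emph{unobstructed} if $H^2(Y,\Theta_Y)=0$, where $\Theta_Y$ is the tangent sheaf. A smooth rational curve is a \emph{line} if its normal bundle is $\sO(1)^{\oplus 2}$, and a \emph{$(-1,-1)$-curve} if its normal bundle is $\sO(-1)^{\oplus 2}$.

We use two standard facts. The first is Kodaira's stability theorem \cite{Kod}: a compact submanifold $B$ of a fibre of a holomorphic submersion extends to a smooth family in the nearby fibres, provided that $H^1(B,N_B)=0$.

The second is a smoothing criterion \cite{Fr,DF}. Let $X$ be a compact complex space of dimension three which either has only ordinary double points, or consists of two smooth components crossing normally. Put $\sT^1={\mathcal E}xt^1(\Omega_X,\sO_X)$. If
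\begin{equation}\label{crit}
H^2(X,\Theta_X)=H^1(X,\sT^1)=0,
\end{equation}
then $\Ext^2(\Omega_X,\sO_X)=0$ and every section of $\sT^1$ is induced by a one-parameter deformation. A section which generates $\sT^1$ gives a smoothing with smooth total space, and the nearby fibres are unobstructed by semicontinuity.

\begin{proposition}\label{ops}
Let $Y,Y_1,Y_2$ be unobstructed and simply connected.
\begin{itemize}
\item[(i)] The blow-up of $Y$ at a point, or along a smooth curve $B$ with $H^1(N_B)=0$, is unobstructed.
\item[(ii)] The manifold obtained from $Y$ by surgery on finitely many disjoint $(-1,-1)$-curves has a complex structure. Its first Chern class agrees with $c_1(Y)$ away from the surgeries.
\item[(iii)] Given lines $L_i\subset Y_i$, there is a simply connected unobstructed threefold $Y_3$ with
$$\chi(Y_3)=\chi(Y_1)+\chi(Y_2)-1,\qquad H_2(Y_3)=\frac{H_2(Y_1)\oplus H_2(Y_2)}{[L_1]-[L_2]},$$
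to which any given finite set of smooth curves in $Y_i\setminus L_i$ with $H^1(N)=0$ deforms. If the $Y_i$ are twistor spaces and the $L_i$ are twistor fibres, then $Y_3$ can be chosen to be a twistor space.
\end{itemize}
\end{proposition}

\begin{proof}
(i) For the blow-up $\pi:\tilde Y\to Y$ with centre $B$, the higher direct images of $\Theta_{\tilde Y}$ vanish, and there is an exact sequence
$$0\longrightarrow\pi_\ast\Theta_{\tilde Y}\longrightarrow\Theta_Y\longrightarrow N_B\longrightarrow 0.$$

(ii) The curves contract to ordinary double points, $\pi:Y\to X$. Since $\pi$ is small, $\pi_\ast\Theta_Y=\Theta_X$. On each curve $C$ we have $H^1(C,\Theta_Y\otimes S^jN_C^\ast)=0$ for all $j\geq 0$, so $R^1\pi_\ast\Theta_Y=0$. Hence $H^2(X,\Theta_X)=0$. The sheaf $\sT^1$ has finite support, so \eqref{crit} holds and $X$ can be smoothed. The smoothing replaces a neighbourhood $S^2\times D^4$ of each curve by $D^3\times S^3$ \cite{Cl}, and on the complement its complex structure is close to that of $Y$.

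(iii) This is the construction of \cite{DF}, where the last assertion is proved. The others do not need a real structure, as we now recall. The exceptional divisor of the blow-up $\tilde Y_i$ along $L_i$ is $E=\oP^1\times\oP^1$, with normal bundle $\sO(1,-1)$. Glue $\tilde Y_1$ to $\tilde Y_2$ along $E$, exchanging the rulings. The resulting space $X$ has $\sT^1\simeq\sO_E$, and there is an exact sequence
$$0\longrightarrow\Theta_X\longrightarrow\Theta_{\tilde Y_1}(-\log E)\oplus\Theta_{\tilde Y_2}(-\log E)\longrightarrow\Theta_E\longrightarrow 0.$$
As $\sO(1,-1)$ has no cohomology, (i) shows that $H^2$ of the middle term vanishes. Since $H^1(\Theta_E)=H^1(\sO_E)=0$, we obtain \eqref{crit}.

A smoothing $Y_3$ has $\chi(Y_3)=\chi(\sO_X)=\chi(Y_1)+\chi(Y_2)-1$. Topologically it is the union of the complements of tubular neighbourhoods of $L_1$ and $L_2$, glued along $S^2\times S^3$. The group $H_2(S^2\times S^3)$ is generated by a push-off of either line, and these push-offs are homologous because $c_1$ equals $4$ on both. The theorems of van Kampen and Mayer--Vietoris give $\pi_1$ and $H_2$. The curves deform by Kodaira's theorem.
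\end{proof}

The topological effect of (ii) is as follows.

\begin{lemma}\label{surgery}
Let $V$ be obtained from a closed, simply connected, oriented $6$-manifold $Y$ by surgery on $r$ disjoint $2$-spheres, whose classes span $K\subset H_2(Y)$. Then $V$ is simply connected,
$$H_2(V)=H_2(Y)/K,\qquad b_3(V)=b_3(Y)+2(r-\rk K),$$
and $w_2(V)$ is induced by $w_2(Y)$. The cubic form and the linear form $p_1$ on $H^2(V)=K^\perp\subset H^2(Y)$ are the restrictions of those of $Y$. Up to a diffeomorphism compatible with these identifications, $V$ depends only on the homology classes of the spheres.
\end{lemma}

\begin{proof}
The trace of the surgeries arises from $Y\times[0,1]$ by attaching $3$-handles, and from $V\times[0,1]$ by attaching $4$-handles. This gives $\pi_1$ and $H_2$. It also shows that classes in $K^\perp$, as well as $p_1$ and $w_2$, extend over the trace, so that the characteristic numbers of the two ends agree. Each surgery lowers the Euler number by $2$, which gives $b_3$. Finally, $\pi_2(Y)=H_2(Y)$, homotopic embeddings of a surface in a $6$-manifold are isotopic, and the framings do not matter because $\pi_2(SO(4))=0$.
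\end{proof}

\section{Rational curves\label{curves}}

Let $Z$ be the twistor space of a compact anti-self-dual $4$-manifold. It is an $S^2$-bundle whose fibres are lines, and $K_Z$ has a square root, of degree $-2$ on the fibres \cite{AHS,Hit}. We denote the class of a fibre by $l$, and in $Z$ we only consider lines of this class.

Let $C\subset Z$ be a smooth rational curve with $c_1\cdot C=2m$, $m\geq 0$. It is cohomologically stable if and only if $N_C\simeq\sO(m-1)^{\oplus 2}$. Blowing up a point of $C$ twists $N_C$ by $\sO(-1)$. Therefore \emph{a cohomologically stable curve becomes a $(-1,-1)$-curve after $m$ of its points are blown up}. For a line, $m=2$.

\subsection{Cohomologically stable curves}
We shall repeatedly move lines through a fixed point.

\begin{lemma}\label{pencil}
Let $L$ be a line in a threefold and $z\in L$. The lines through $z$ close to $L$ meet one another only at $z$, with distinct tangents. Their tangents fill an open subset of $\oP(T_z)$, and they cover a neighbourhood of every other point of $L$. Given finitely many compact curves, a general one of these lines meets them at most at $z$, and is not tangent to them.
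\end{lemma}

\begin{proof}
After $z$ is blown up, $L$ has trivial normal bundle. A neighbourhood of it is therefore foliated by a two-parameter family of its deformations, transverse to the exceptional plane. The leaves meeting a given curve depend on at most one parameter.
\end{proof}

\begin{proposition}\label{stable}
Let $C\subset Z$ be a smooth rational curve. For some $j\geq0$ the class $[C]+jl$ contains a cohomologically stable smooth rational curve with ample normal bundle.
\end{proposition}

\begin{proof}
We smooth combs, as in \cite{GHS}. Let $X$ be the union of $C$ and disjoint lines $L_i$, each meeting $C$ at a single point $q_i$, which is a node of $X$. For a component $D$ of $X$, the bundle $N_X|_D$ consists of sections of $N_D$ with at most simple poles at the nodes, in the direction of the other branch \cite[\S2]{GHS}. The subsheaf $N_D\subset N_X|_D$ consists of the sections which do not smooth the nodes to first order. In particular $N_X|_{L_i}\simeq\sO(2)\oplus\sO(1)$.

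Consider a bundle $\sO(a)\oplus\sO(b)$ with $a\geq b$. Allowing a pole in a direction outside the first summand yields $\sO(a)\oplus\sO(b+1)$, with the first summand unchanged. By Lemma \ref{pencil}, lines in such directions can be attached at any point of $C$. After attaching enough of them, $N_X$ is ample on every component. Since $X$ is a tree, $N_X$ is then globally generated and $H^1(N_X)=0$. Hence $X$ deforms to a smooth rational curve with ample normal bundle.

We may thus assume that $N_C$ is ample. Write
$$N_C\otimes K_Z^{1/2}\simeq\sO(a-1)\oplus\sO(-a-1),\qquad a\geq 0,$$
so that this bundle has $h^0=a$. If $a>0$, attach one line $L$ at $q\in C$, in a direction outside the first summand. Then
$$(N_X\otimes K_Z^{1/2})|_C\simeq\sO(a-1)\oplus\sO(-a).$$
A section of $N_X\otimes K_Z^{1/2}$ restricts on $C$ to a section of the first summand, so it does not smooth the node. Its restriction to $L$ is therefore a section of $N_L\otimes K_Z^{1/2}\simeq\sO(-1)^{\oplus2}$, and is zero. It follows that the section vanishes at $q$, and that $h^0(N_X\otimes K_Z^{1/2})\leq a-1$. As before, $X$ deforms to a smooth rational curve with ample normal bundle. By semicontinuity this curve has a smaller value of $a$, and we conclude by induction.
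\end{proof}

\subsection{Threefolds with prescribed Todd genus}
If $Y'$ is the blow-up of $Y$ at points $z_i$, we write $H_2(Y')=H_2(Y)\oplus\bigoplus\oZ e_i$, where $e_i$ is the class of a projective line in the $i$-th exceptional plane.

\begin{proposition}\label{blocks}
For every integer $\chi$ there exist a simply connected unobstructed threefold $Y$ with $\chi(Y)=\chi$, a line $\Gamma\subset Y$ of class $l$, points $z_0,\dots,z_r$, and a finite (possibly empty) set of smooth rational curves $R_j$, such that:
\begin{itemize}
\item[(i)] $z_0$ is the only one of the points which lies on $\Gamma$, and each $R_j$ meets $\Gamma$ at most at $z_0$, without being tangent to it;
\item[(ii)] in the blow-up $Y'$ of $z_0,\dots,z_r$, the $R_j$ become disjoint $(-1,-1)$-curves;
\item[(iii)] modulo the classes of these curves, $H_2(Y')$ is generated by $l$ and $e_0$.
\end{itemize}
\end{proposition}

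\begin{proof}
\emph{The case $\chi\leq1$.} We find $Y$ with $H_2(Y)=\oZ l$. It then suffices to take one point $z_0\in\Gamma$ and no curves $R_j$. For $\chi=1$ take $\oP^3$.

For $\chi=0$ we use a threefold similar to those of Kato \cite{Kato}. Let $S$ be the blow-up of $\oP^1\times\oP^1$ at a point, with exceptional curve $E$. Let $U_1,U_2$ be the $\cx^\ast$-bundles on $S$ associated with $\sO(1,-1)$ and $\sO(E)$, and put
$$W=(U_1\times_SU_2)\big/\{(e^t,e^{it})\,;\,t\in\cx\}.$$
Then $\rho:W\to S$ is a principal elliptic bundle, diffeomorphic to the $T^2$-bundle with the Chern classes of $U_1$ and $U_2$. These classes define a surjection $H_2(S)\to\oZ^2$, whose kernel is generated by the class of bidegree $(1,1)$. By the homotopy sequence, $W$ is simply connected and $\rho_\ast$ identifies $H_2(W)$ with this kernel.

We have $\rho_\ast\sO_W\simeq R^1\rho_\ast\sO_W\simeq\sO_S$, so $\chi(W)=0$. Moreover $\Theta_W$ is an extension of $\rho^\ast\Theta_S$ by $\sO_W$, and neither $\sO_S$ nor $\Theta_S$ has higher cohomology. The Leray spectral sequence shows that $W$ is unobstructed.

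Over $S\setminus E$ the bundle $U_2$ is trivial, which gives a local biholomorphism from $U_1|_{S\setminus E}$ to $W$. On the other hand, the $\cx^\ast$-bundle of $\sO(1,-1)$ over $\oP^1\times\oP^1$ is the complement of two skew lines in $\oP^3$. A general line of $\oP^3$ projects isomorphically to a curve of bidegree $(1,1)$ avoiding the blown-up point. Its image in $W$ is therefore a line which generates $H_2(W)$.

For $\chi<0$, glue $1-\chi$ copies of $W$ by Proposition \ref{ops}(iii). At each step a second line, disjoint from the one used for gluing, survives.

\emph{The case $\chi\geq2$.} Some iterated blow-up $S$ of $\oP^2$ carries a scalar-flat K\"ahler metric, and so do its further blow-ups \cite{KLP}. We may therefore assume that $S$ has no nonzero holomorphic vector fields. The metric is anti-self-dual, and its twistor space $Z_1$ is then unobstructed \cite[\S2]{LS}. We have $\chi(Z_1)=1+b_+(S)=2$ \cite{Hit}.

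The complex structure of $S$ embeds it holomorphically in $Z_1$ as a section of the twistor fibration. Hence $H_2(Z_1)=\oZ l\oplus H_2(S)$ is generated by smooth rational curves. By Proposition \ref{stable} we may take them to have ample normal bundles. Now glue $\chi-1$ copies of $Z_1$ along twistor fibres disjoint from these curves. We obtain a simply connected unobstructed twistor space $Y$ with $\chi(Y)=\chi$, whose $H_2$ is still generated by smooth rational curves. By Proposition \ref{stable}, it is generated by $l$ and by cohomologically stable curves $C_j$ with ample normal bundles. After a general deformation the $C_j$ are disjoint. Mark $\frac12c_1\cdot C_j$ points on each $C_j$.

It remains to relate the marked points to one another. Say that two distinct points are \emph{joined} if they lie on a line. This is an open condition on the pair, since $H^1(\sO(-1))=0$, and every point is joined to some other point. As $Y$ is connected, any two points are connected by a chain of joined points.

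Fix two distinct points $v,v'$ on a line $L$, and connect every marked point to $v$ by such a chain. Move the points of the chains, other than the initial ones, slightly and one at a time into general position. By Lemma \ref{pencil}, each new line then meets the curves chosen before it only at its initial point, and is not tangent to them. The chains now end at points close to $v$. Choose a general point $z_0$ close to $v'$, and join it to these endpoints by lines close to $L$. By Lemma \ref{pencil} again, each of the last lines meets the earlier curves only at its endpoint, and they meet one another only at $z_0$, always with distinct tangents.

Let $z_1,\dots,z_r$ be the marked points and the points of the chains. Let the $R_j$ be the curves $C_j$ together with all the joining lines, and let $\Gamma$ be a general line through $z_0$. Then (i) and (ii) hold. A line joining $z_i$ to $z_{i'}$ gives the relation $l=e_i+e_{i'}$, and $C_j$ expresses $[C_j]$ as a sum of classes $e_i$. This proves (iii).
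\end{proof}

\subsection{Curves from the flat twistor space}
We need one curve whose genus is large compared with its degree. The maximal minors of a general $10\times9$ matrix of linear forms on $\oP^3$ define a smooth connected curve $B$, with
$$0\longrightarrow\sO(-10)^{\oplus 9}\longrightarrow\sO(-9)^{\oplus 10}\longrightarrow I_B\longrightarrow0.$$
It has degree $45$ and genus $196$. Such determinantal curves are cohomologically stable (see \cite{Ellia,Bi}), but we only need that $H^1(N_B)=0$. To see this, note that $R{\mathcal H}om(I_B,I_B)$ is represented by a complex of sums of $\sO(-1),\sO,\sO(1)$, in degrees $-1,0,1$. Hence $\Ext^2(I_B,I_B)=0$. The cohomology sheaves of this complex are $\sO_{\oP^3}$ and $N_B$, so $H^1(N_B)\simeq\Ext^2(I_B,I_B)$.

A \emph{piece} is one of the following curves in $\oP^3$: a line, a smooth conic, the determinantal curve above, or an ordered pair of incident lines. Its components are called \emph{centres}. In a pair, the second line is blown up after the first. Its strict transform has normal bundle $\sO(1)\oplus\sO$, so that $H^1(N)=0$ for every centre. Each blow-up along a curve adds to $H_2$ the class $f_i$ of a general fibre of the exceptional divisor, and $c_1\cdot f_i=1$.

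\begin{proposition}\label{flat}
Let $Y'$ be as in Proposition \ref{blocks}. Take any finite list of pieces, the first two of which are lines, and let $B_1,\dots,B_n$ be their centres. Then there is an unobstructed threefold $\tilde Y$, obtained from $Y'$ by blowing up $n$ smooth curves in succession, with the following properties.
\begin{itemize}
\item[(i)] The $i$-th curve has the genus of $B_i$. Its class is $(\deg B_i)\,l$, unless $B_i$ is the second line of a pair, in which case it is $l-f_{i-1}$.
\item[(ii)] $\tilde Y$ contains the following pairwise disjoint $(-1,-1)$-curves: the $R_j$, a curve of class $l-e_0-f_1-f_2$, and a curve of class
$$l-f_{i_1}-f_{i_2}-f_{i_3}-f_{i_4}$$
for any four centres which belong to four different pieces.
\end{itemize}
\end{proposition}

\begin{proof}
Blow up $\Gamma\times\{0\}$ in $Y\times\cx$ and delete the strict transform of $Y\times\{0\}$. The result is a submersion $\mathcal Y\to\cx$ with fibre $Y$ over $t\neq0$. Its central fibre is the total space of $N_\Gamma$, i.e.\ the twistor space $\oP^3\setminus\ell_\infty$ of the flat $\oR^4$. The closure of $\{z_0\}\times\cx^\ast$ is a section, which meets the central fibre at a point $z$. The closure of $R_j\times\cx^\ast$ meets the central fibre in an affine line through $z$ if $z_0\in R_j$, and misses it otherwise. Let $A\subset\oP^3$ be the union of $\ell_\infty$, $z$ and these affine lines.

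Move the pieces by independent general elements of $PGL(4,\cx)$. They are then disjoint from one another and from $A$. Call a line of $\oP^3$ a \emph{transversal} if it meets four of the pieces.

For a fixed line, meeting a translate of a piece is a condition of codimension one on the group element. Meeting it twice, tangentially, or at its node has codimension at least two. For two fixed distinct lines, meeting both has codimension at least two, because $PGL(4,\cx)$ is $2$-transitive. Lines depend on four parameters, and those meeting $A$ on three. It follows that a transversal avoids $A$, meets exactly four pieces, and meets each of them once, at a smooth point and not tangentially. Pairs of distinct incident lines depend on seven parameters, while two transversals impose eight conditions. Hence distinct transversals are disjoint.

Take four centres from different pieces. The lines meeting one centre form an ample divisor in the Grassmannian, so some line $L$ meets all four. After the blow-ups, its normal bundle is the subsheaf of $N_L$ consisting of sections whose values at the four points lie in the tangent directions of the centres. This bundle has degree $-2$. Its space of sections is the tangent space to the fibre product, over the Grassmannian, of the four incidence varieties. By Kleiman's theorem \cite{Kl} this fibre product is reduced and finite. The normal bundle thus has no sections, and $L$ becomes a $(-1,-1)$-curve.

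Next, the planes spanned by $z$ and $B_1$, and by $z$ and $B_2$, intersect in a line $L_0$. This is a general line through $z$, so it meets $A$ only at $z$. It meets no other piece. It also meets no transversal, since this would put six conditions on five parameters. As the two planes are distinct, $L_0$ becomes a $(-1,-1)$-curve when $z$, $B_1$ and $B_2$ are blown up.

Now blow up the section through $z$ in $\mathcal Y$. By Kodaira's theorem the first centre extends to a family in the nearby fibres. Blow up this family, and continue with the remaining centres. Finally, the $(-1,-1)$-curves just found extend to the nearby fibres as well. Let $\tilde Y$ be the fibre over a small $t\neq 0$. It is unobstructed by Proposition \ref{ops}(i). The disjointness statements, including those involving $A$ and hence the $R_j$, are open conditions. The classes are as stated, because intersection numbers with the exceptional divisors are constant, and a curve of degree $d$ in the central fibre maps to $\Gamma$ with degree $d$.
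\end{proof}

\section{Six-manifolds\label{six}}

We use the classification due to Wall, Jupp and Zhubr \cite{Wall,Jupp,Zh}. Consider closed, simply connected, oriented smooth $6$-manifolds with torsion-free homology. If two of them have the same $b_3$, then every isomorphism of $H^2$ which preserves the cubic form, $p_1$ and $w_2$ is induced by an orientation-preserving diffeomorphism. Conversely, a symmetric trilinear form, a linear form $p_1$ and a class $w_2$ are realised if and only if $u^3\equiv p_1u \pmod{48}$ for all integral lifts $u$ of $w_2$.

For a lift $c$ of $w_2$ we combine the invariants into the \emph{index polynomial}
\begin{equation}\label{index}
F(x)=\tfrac1{48}\bigl((c+2x)^3-p_1(c+2x)\bigr),\qquad x\in H^2.
\end{equation}
It is integer-valued, satisfies $F(-c-x)=-F(x)$, and, together with $c$, determines the cubic form and $p_1$. For a complex threefold $Y$ we take $c=c_1$, and then $F(0)=\chi(Y)$ by the Riemann--Roch theorem.

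\subsection{The index polynomial of a blow-up}
Fix a lattice $\Lambda$ and a surjection $c:\Lambda\to\oZ$. Choose $s\in\Lambda$ with $c(s)=1$, and a basis $w_1,\dots,w_m$ of $\Lambda_0=\Ker c$. We view elements of $\Lambda$ as linear functions on $\Lambda^\ast$. Let $\sA$ be the group of integer-valued polynomials $F$ on $\Lambda^\ast$ of degree at most three with
$$F(-c-x)=-F(x),\qquad F(0)=0.$$
The involution $x\mapsto-c-x$ sends $s$ to $-1-s$, and $w\in\Lambda_0$ to $-w$. Set
$$P(\lambda)=\frac{\lambda(\lambda+1)(2\lambda+1)}6,\qquad Q(w,\lambda)=w\binom{\lambda+1}2 .$$
These belong to $\sA$ for $\lambda\in s+\Lambda_0$ and $w\in\Lambda_0$.

\begin{lemma}\label{generate}
The polynomials $P(\lambda)$ and $Q(w,\lambda)$, with $\lambda\in s+\Lambda_0$ and $w\in\Lambda_0$, generate $\sA$.
\end{lemma}

\begin{proof}
On the hyperplane $s=0$ they restrict to $P(v)$ and $w\binom{v+1}2$, with $v,w\in\Lambda_0$ arbitrary. The identities
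\begin{gather*}
\tbinom{v+1}3=v\tbinom{v+1}2-P(v),\qquad \tbinom{v+1}2=P(v)-2\tbinom{v+1}3,\\
v=\tbinom{v+1}2-\tbinom{-v+1}2,\qquad vv'=\tbinom{v+v'+1}2-\tbinom{v+1}2-\tbinom{v'+1}2
\end{gather*}
show that the group generated by the restrictions contains
$$w_i,\quad \tbinom{w_i+1}2,\quad\tbinom{w_i+1}3,\quad w_iw_j,\quad w_i\tbinom{w_j+1}2,\quad w_iw_jw_k.$$
These span the integer-valued polynomials of degree at most three which vanish at the origin.

We may therefore assume that $F\in\sA$ vanishes on $s=0$. By symmetry it also vanishes on $s=-1$, and
$$F=s(s+1)\bigl(\alpha(2s+1)+w\bigr),\qquad\alpha\in\oQ,\quad w\in\Lambda_0\otimes\oQ.$$
Integrality on $s=1$ gives $6\alpha\in\oZ$ and $2w\in\Lambda_0$. Hence $F=6\alpha P(s)+Q(2w,s)$.
\end{proof}

A \emph{marking} of a simply connected threefold $Y$ is a homomorphism $\theta:H_2(Y)\to\Lambda$ with $c\circ\theta=c_1$. Composing the index polynomial of $Y$ with $\theta^\ast:\Lambda^\ast\to H^2(Y)$ gives a polynomial $F_\theta$ on $\Lambda^\ast$.

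Let $\tilde Y$ be the blow-up of $Y$ along a smooth curve $B$ of genus $g$, with exceptional divisor $E$ and fibre class $f$. Extend $\theta$ by $\theta(f)=\lambda$, where $\lambda\in s+\Lambda_0$. Then $\theta^\ast x$ is replaced by $\theta^\ast x-\lambda(x)E$. For $y\in H^2(Y)$ and $u\in\oZ$, the standard blow-up formulae read
\begin{align*}
(y-uE)^3&=y^3-3u^2\,y\cdot B+u^3\deg N_B,\\
p_1(\tilde Y)(y-uE)&=p_1(Y)y-3\,y\cdot B+u\deg N_B.
\end{align*}
Put $\beta=\theta[B]$, so that $\deg N_B=c(\beta)+2g-2$. Substituting in \eqref{index}, we find that $F_\theta$ increases by
\begin{equation}\label{change}
Q\bigl(c(\beta)\lambda-\beta,\lambda\bigr)+\bigl(g-1-c(\beta)\bigr)P(\lambda).
\end{equation}

We apply this to Proposition \ref{flat}. Mark $Y'$ by $\theta(\alpha)=(c_1\cdot\alpha)s$, so that $\theta(l)=4s$. Give each centre a \emph{label} $w\in\Lambda_0$, meaning that $\theta(f_i)=s+w$. By \eqref{change}, a smooth piece of degree $d$ and genus $g$ with label $w$ contributes
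\begin{equation}\label{delta}
\delta_{d,g}(w)=4d\,Q(w,s+w)+(g-1-4d)P(s+w)
\end{equation}
to $F_\theta$. A pair of lines with labels $w,w'$ contributes
\begin{equation}\label{pair}
\delta_{1,0}(w)+Q(3w'+w,s+w')-4P(s+w').
\end{equation}
Pieces can be added but not subtracted, so the next statement is needed for sums rather than for integer combinations.

\begin{proposition}\label{monoid}
Every element of $\sA$ is a sum of contributions of labelled pieces.
\end{proposition}

\begin{proof}
Let $\Sigma\subset\sA$ be the monoid of such sums. We first show that it is a group. Let $U$ be the rational span of the group $\Sigma\cap(-\Sigma)$. If a sum of elements of $\Sigma$ lies in $U$, then some positive multiple of it is invertible in $\Sigma$, and hence so is each summand.

By \eqref{delta} we have $\delta_{1,0}(0)=-5P(s)$ and $\delta_{45,196}(0)=15P(s)$. Thus
\begin{equation}\label{null}
3\,\delta_{1,0}(0)+\delta_{45,196}(0)=0,
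\end{equation}
and $P(s)\in U$. A direct computation gives
$$\delta_{d,g}(w)+\delta_{d,g}(-w)=2(g-1-4d)P(s)+(g-1)(2s+1)w^2.$$
The coefficient $g-1$ is negative for a line and positive for the determinantal curve. A positive combination of the two expressions is therefore a multiple of $P(s)$, and it follows that $(2s+1)w^2\in U$ for all $w\in\Lambda_0$.

Let $\iota$ be the involution of $\sA$ which fixes $s$ and changes the signs of the $w_i$. It preserves $\Sigma$. Elements of $\sA$ are odd polynomials in $2s+1,w_1,\dots,w_m$, so the $\iota$-invariant ones are rational combinations of $P(s)$ and the $(2s+1)w^2$. Hence $F+\iota F\in U$ for every $F\in\Sigma$, and $F$ is invertible.

The group $\Sigma$ contains $\delta_{2,0}(w)-2\delta_{1,0}(w)=P(s+w)$. By \eqref{pair} it then contains $Q(3w'+w,s+w')$ for all $w,w'\in\Lambda_0$. Lemma \ref{generate} shows that $\Sigma=\sA$.
\end{proof}

\subsection{Torsion}
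The following lemma allows us to work with lattices.

\begin{lemma}\label{torsion}
A closed, simply connected, oriented $6$-manifold $M$ is obtained from one with torsion-free homology, $M'$, by surgery on disjoint $2$-spheres with linearly independent classes.
\end{lemma}

\begin{proof}
The Hurewicz map $\pi_3(M)\to H_3(M)$ is onto, and torsion classes have zero intersection numbers. By the Whitney trick, generators of the torsion of $H_3(M)$ are represented by disjoint embedded $3$-spheres. Their normal bundles are trivial, since $\pi_2(SO(3))=0$. Let $T$ be their union, and let $M'$ be the result of surgery on $T$. It is simply connected, and
$$H_2(M')=H_2(M\setminus T)\simeq H^4(M,T).$$
The torsion of this group is that of $H_3(M,T)$, which is the quotient of $H_3(M)$ by its torsion. Hence $H_2(M')$ is free, and so is all of $H_\ast(M')$ by duality. We recover $M$ by surgery on the meridian $2$-spheres. Their classes are the images of the generators of $H^3(T)$, and are independent because $H^3(M)\to H^3(T)$ is zero.
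\end{proof}

\subsection{Proof of Theorem A}
Let $M$ and $c$ be as in (ii). Choose $M'$ as in Lemma \ref{torsion}, put $\Lambda=H_2(M')$, and let $\kappa_1,\dots,\kappa_q\in\Lambda$ be the classes of the $2$-spheres. By Lemma \ref{surgery}, $c$ pulls back to a surjection $c:\Lambda\to\oZ$ which lifts $w_2(M')$ and vanishes on the $\kappa_i$. Let $F$ be the index polynomial of $(M',c)$. Take $Y'$ from Proposition \ref{blocks} with $\chi=F(0)$, marked as above.

\emph{The choice of pieces.} The group $\sA$ is finitely generated. By Proposition \ref{monoid}, it is generated as a monoid by the contributions of finitely many labelled pieces. Choose $N\geq1$ so that the box
$$D=\Bigl\{\sum n_iw_i\,;\,|n_i|\leq N\Bigr\}\subset\Lambda_0$$
contains their labels and all the $\kappa_i$.

Begin the list of pieces with five lines for each label in $D$, the first two having label $0$. We call these lines \emph{auxiliary}. The difference between $F$ and the polynomial $F_\theta$ obtained so far lies in $\sA$, since both equal $\chi$ at the origin. We can therefore add pieces with labels in $D$ until $F_\theta=F$. Finally, add $n$ \emph{packets}, each consisting of three lines and one determinantal curve, all with label $0$. By \eqref{null} these do not change $F_\theta$. Let $\tilde Y$ be the threefold provided by Proposition \ref{flat}.

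\emph{The kernel of the marking.} We claim that $\theta:H_2(\tilde Y)\to\Lambda$ is onto, and that its kernel is generated by classes of curves from Proposition \ref{flat}(ii). The marking vanishes on the $R_j$ and on $l-e_0-f_1-f_2$. It vanishes on $l-f_{i_1}-\dots-f_{i_4}$ whenever the four labels add up to zero. Let $G$ be the quotient of $H_2(\tilde Y)$ by all these classes. By Proposition \ref{blocks}(iii), $G$ is generated by $l$, $e_0$ and the $f_i$.

Two centres with the same label $w$ can be completed by the same three auxiliary lines, with labels $-w,0,0$. They therefore give the same element $f(w)$ of $G$. Moreover $l=4f(0)$ and $e_0=2f(0)$ in $G$. Put $h(w)=f(w)-f(0)$. Using four auxiliary lines, one of them with label $0$, we get
$$h(w)+h(w')+h(w'')=0\qquad\text{for }w,w',w''\in D,\quad w+w'+w''=0.$$
Hence $h(\sum n_iw_i)=\sum n_ih(w_i)$ on $D$. Thus $G$ is generated by $f(0),h(w_1),\dots,h(w_m)$, and $\theta$ maps these to the basis $s,w_1,\dots,w_m$ of $\Lambda$. This proves the claim.

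\emph{The surgery.} Let $\mathcal R$ be a set of curves from Proposition \ref{flat}(ii) whose classes generate $\Ker\theta$, and let $V$ be the result of surgery on them. By Lemma \ref{surgery}, $V$ is simply connected with $H_2(V)=\Lambda$, so its homology is torsion-free. The class $c$ lifts $w_2(V)$, and the index polynomial of $(V,c)$ is $F$. Define $k$ by
\begin{equation}\label{k}
2k=b_3(V)-b_3(M')=b_3(\tilde Y)+2\bigl(|\mathcal R|-\rk\Ker\theta\bigr)-b_3(M').
\end{equation}
If $k\geq0$, the classification theorem gives an orientation-preserving diffeomorphism $V\simeq M'_k$ which induces the identity of $\Lambda$.

For each $i$, take the curve determined by four auxiliary lines with labels $-\kappa_i,0,0,0$. The marking sends its class to $\kappa_i$. These curves are distinct and do not belong to $\mathcal R$, because the $\kappa_i$ are independent. By Lemmas \ref{surgery} and \ref{torsion}, surgery on them turns $V$ into $M_k$. Thus $M_k$ is obtained from the unobstructed threefold $\tilde Y$ by surgery on disjoint $(-1,-1)$-curves. By Proposition \ref{ops}(ii) it has a complex structure, which induces the given orientation. Its first Chern class is $c$, since $c_1(\tilde Y)=c\circ\theta$.

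\emph{The values of $k$.} Fix a generating set of classes for $n=0$. For general $n$ we obtain a generating set $\mathcal R$ by adding one curve for each centre in the packets, namely one which meets this centre and three auxiliary lines with label $0$. Each packet then raises both $|\mathcal R|$ and $\rk\Ker\theta$ by $4$, and raises $b_3(\tilde Y)$ by $2\cdot196$. So \eqref{k} gives $k=k_1+196n$, with $k_1$ independent of $n$.

Any four of the $3n$ lines in the packets determine a further curve with class in $\Ker\theta$, and adding it to $\mathcal R$ raises $k$ by one. We thus obtain every $k\geq0$ with
$$k_1+196n\leq k\leq k_1+196n+\tbinom{3n}4 .$$
These intervals cover all large integers.\hfill$\Box$

\begin{remark}
Replacing $c$ by $-c$ changes the sign of $F(0)$. Part (i) of Theorem A therefore needs only the case $\chi\leq1$ of Proposition \ref{blocks}, and does not depend on the results about scalar-flat K\"ahler surfaces.
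\end{remark}

\begin{remark}
The construction cannot give spin manifolds. The surgeries only kill classes on which $c_1$ vanishes, and the fibres $f_i$ have $c_1\cdot f_i=1$.
\end{remark}

\section{Examples: $b_2=1$ and cubic forms}

In some cases no summands $S^3\times S^3$ are needed. Let $\tilde Y$ be the blow-up of $\oP^3$ along $n\geq5$ general lines, all with label $0$, and take $\Lambda=\oZ s$. Any four of the lines have two transversals. The proof of Proposition \ref{flat} shows that these give $2\binom n4$ disjoint $(-1,-1)$-curves.

The kernel of the marking has rank $n$. A basis is given by one transversal for each of the five quadruples among the first five lines, together with one transversal meeting each further line and three of the first five. Surgery on these $n$ curves and on $k$ others gives a simply connected complex threefold with
$$H^2=\oZ c_1,\qquad c_1^3=64-10n,\qquad c_1c_2=24,\qquad b_3=2k,$$
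for every $k$ with $0\leq k\leq2\binom n4-n$. For $n=k=5$ these are the invariants of a Fano threefold of index one and degree $14$. For $k=0$ we obtain infinitely many complex threefolds with the homology groups of $\oP^3$.

We finally return to the question of Okonek and Van de Ven.

\begin{corollary}\label{cubic}
Every cubic form on a finite-dimensional rational vector space is isomorphic to the cup form on $H^2(X,\oQ)$ of a simply connected compact complex threefold $X$.
\end{corollary}

\begin{proof}
For the zero vector space take $X=S^3\times S^3$ \cite{CE}. Otherwise choose a lattice on which the associated trilinear form takes values in $48\oZ$. Put $p_1=0$, and let $w_2$ be the reduction of any primitive vector. These data satisfy the congruence recalled at the beginning of \S\ref{six}, so they are realised by a simply connected $6$-manifold $M$, which is almost complex and not spin. By Theorem A some $M_k$ is complex, and it has the same cubic form as $M$.
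\end{proof}

\begin{thebibliography}{99}

\bibitem{AHS} M.F. Atiyah, N.J. Hitchin and I.M. Singer, \emph{Self-duality in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London Ser. A 362 (1978).

\bibitem{Bi} R. Bielawski, \emph{Hyperk\"ahler manifolds of curves in twistor spaces}, SIGMA 10 (2014), 033.

\bibitem{BZ} R. Bielawski and N. Zhang, \emph{Hyperk\"ahler geometry of rational curves in twistor spaces}, arXiv preprint, 2021.

\bibitem{CE} E. Calabi and B. Eckmann, \emph{A class of compact, complex manifolds which are not algebraic}, Ann. of Math. 58 (1953).

\bibitem{Cl} C.H. Clemens, \emph{Double solids}, Adv. Math. 47 (1983).

\bibitem{DF} S. Donaldson and R. Friedman, \emph{Connected sums of self-dual manifolds and deformations of singular spaces}, Nonlinearity 2 (1989).

\bibitem{Ellia} Ph. Ellia, \emph{Exemples de courbes de $\oP^3$ \`a fibr\'e normal semi-stable, stable}, Math. Ann. 264 (1983).

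\bibitem{Fr} R. Friedman, \emph{Simultaneous resolution of threefold double points}, Math. Ann. 274 (1986).

\bibitem{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem{HS} K. Hashimoto and T. Sano, \emph{Examples of non-K\"ahler Calabi--Yau $3$-folds with arbitrarily large $b_2$}, Geom. Topol. 27 (2023).

\bibitem{Hit} N.J. Hitchin, \emph{K\"ahlerian twistor spaces}, Proc. London Math. Soc. 43 (1981).

\bibitem{Jupp} P.E. Jupp, \emph{Classification of certain $6$-manifolds}, Proc. Cambridge Philos. Soc. 73 (1973).

\bibitem{Kato} Ma. Kato, \emph{Examples of simply connected compact complex $3$-folds}, Tokyo J. Math. 5 (1982).

\bibitem{KLP} J. Kim, C. LeBrun and M. Pontecorvo, \emph{Scalar-flat K\"ahler surfaces of all genera}, J. Reine Angew. Math. 486 (1997).

\bibitem{Kl} S.L. Kleiman, \emph{The transversality of a general translate}, Compositio Math. 28 (1974).

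\bibitem{Kod} K. Kodaira, \emph{On stability of compact submanifolds of complex manifolds}, Amer. J. Math. 85 (1963).

\bibitem{LB} C. LeBrun, \emph{Topology versus Chern numbers for complex $3$-folds}, Pacific J. Math. 191 (1999).

\bibitem{LS} C. LeBrun and M. Singer, \emph{Existence and deformation theory for scalar-flat K\"ahler metrics on compact complex surfaces}, Invent. Math. 112 (1993).

\bibitem{LT} P. Lu and G. Tian, \emph{The complex structures on connected sums of $S^3\times S^3$}, in: Manifolds and geometry (Pisa, 1993), Cambridge Univ. Press, 1996.

\bibitem{OV} Ch. Okonek and A. Van de Ven, \emph{Cubic forms and complex $3$-folds}, Enseign. Math. 41 (1995).

\bibitem{Taubes} C.H. Taubes, \emph{The existence of anti-self-dual conformal structures}, J. Differential Geom. 36 (1992).

\bibitem{Wall} C.T.C. Wall, \emph{Classification problems in differential topology. V. On certain $6$-manifolds}, Invent. Math. 1 (1966).

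\bibitem{Yau} S.-T. Yau, \emph{Open problems in geometry}, Proc. Sympos. Pure Math. 54, Part 1, Amer. Math. Soc., 1993.

\bibitem{Zh} A.V. Zhubr, \emph{Closed simply connected $6$-manifolds: proofs of classification theorems}, St. Petersburg Math. J. 12 (2001).

\end{thebibliography}

\end{document}
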